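\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand\subsubsec[1]{\medskip\textbullet~\emph{#1.}~}
\def\pa{\partial}
\def\sm{\setminus}
\def\wh{\widehat}
\def\ve{\varepsilon}
\def\bz{\boldsymbol z}
\def\bD{\mathbf D}
\def\D{\mathbb D}
\def\H{\mathbb H}
\def\R{\mathbb R}
\def\E{\mathbf E}
\def\P{\mathbf P}
\def\SLE{\mathrm{SLE}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\DeclareMathOperator{\crad}{crad}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{egs*}{Examples}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Screened vertex observables and the near-critical Cardy formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the scaling limits of the Fourier--Walsh coefficients, of all orders, of a crossing event in critical site percolation on the triangular lattice. The coefficient of order $n$ is the correlation function of the radial four-leg operator with $n-1$ screened vertex fields. It is an explicit period integral on a hyperelliptic curve of genus $n-1$. Summing the coefficients, we obtain an exact formula for near-critical crossing probabilities: an everywhere convergent series whose constant term is Cardy's formula.
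\end{abstract}

\maketitle

\section{Introduction and results}

In this paper we use screened vertex observables to compute the crossing probabilities of near-critical percolation. For every $n$ we find the scaling limit of the correlation between a critical crossing event and the colors of $n$ interior sites. We then show that these limits can be summed throughout the near-critical window.

Two questions lie behind this. Kang and Makarov \cite{KM12} proved that neutral multi-vertex fields give martingale-observables of radial SLE, and they pointed to screening as a source of further ones. The first question is which quantities of a lattice model such observables compute, especially when many interior points are involved. The second, put forward by Makarov and Smirnov \cite{MS10}, is what becomes of the observables away from the critical point. It can be approached when the model has a massive harmonic or holomorphic observable, as loop-erased random walk does \cite{BBK08,CW21}. No such observable is known for percolation. Its near-critical scaling limit exists \cite{GPS18} and is singular with respect to the critical one \cite{NW09}, but to our knowledge there has been no formula for its crossing probabilities.

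\subsection{Crossing events}

A \emph{quad} $\bD=(D;x_1,x_2,x_3,x_4)$ is a simply connected domain with four distinct prime ends, its \emph{corners}, in counterclockwise order. We call the arcs $(x_1x_2)$ and $(x_3x_4)$ black and the other two white. In a \emph{lattice quad} $\bD^\eta$ the domain is made of hexagons of the honeycomb lattice of mesh $\eta$, and the corners are boundary vertices. We write $\bD^\eta\to\bD$ if the domains are uniformly bounded and there are conformal maps $\D\to D^\eta$ that converge locally uniformly to a conformal map $\D\to D$, together with the preimages of the corners.

Color the hexagons black or white, independently and with equal probabilities. Let $\sigma(z)=1$ if the hexagon containing $z$ is black, and $\sigma(z)=-1$ otherwise. Let $f$ be the indicator of the event that a black path joins the two black arcs. The \emph{Fourier--Walsh coefficients} of $f$ are
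$$\Phi_n(\bD^\eta;\bz)=\E\,[f\,\sigma(z_1)\cdots\sigma(z_n)],\qquad \bz=(z_1,\dots,z_n),$$
for points in distinct hexagons. Their sizes govern noise sensitivity \cite{BKS99,GPS10}.

\subsection{The correlation functions}\label{ss: F}

We first define functions $F_n$ for the quad $(\H;x_1,x_2,x_3,\infty)$, $x_1<x_2<x_3$. Put $C_0=\Gamma(2/3)/\Gamma(1/3)^2$ and $\chi=(x_2-x_1)/(x_3-x_1)$. Cardy's formula \cite{Cardy92} is
$$F_0=C_0\int_0^\chi\big(t(1-t)\big)^{-2/3}\,dt.$$
For $z_j\in\H$ with $\Re z_1<\dots<\Re z_n$, let $y_j=\Im z_j$ and
$$A(u)=\prod_{i=1}^3(u-x_i),\qquad Y(u)=\prod_{j=1}^n\sqrt{(u-z_j)(u-\bar z_j)}.$$
The branch of $Y$ is holomorphic off the vertical cuts $[\bar z_j,z_j]$, with $Y(u)\sim u^n$ at infinity. Let $c_j$ be a counterclockwise loop around the $j$-th cut. Set $J_1=1$ and
\begin{equation}\label{eq: J}
J_n=\oint_{c_1}\!\cdots\oint_{c_{n-1}}\ \prod_{k<l}(u_k-u_l)^3\ \prod_{k=1}^{n-1}\frac{A(u_k)}{Y(u_k)^3}\,\frac{du_k}{2\pi i},\qquad(u_k\in c_k).
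\end{equation}
For $n\ge1$ we define
\begin{equation}\label{eq: F}
F_n=3C_0\prod_{i<k\le3}(x_k-x_i)^{1/3}\ \prod_{j=1}^n\frac{y_j^{3/4}}{|A(z_j)|}\ \prod_{j<k}\big|(z_j-z_k)(z_j-\bar z_k)\big|^{3/2}\ J_n.
\end{equation}
This extends to a symmetric real-analytic function of distinct points $z_j$ (Lemma~\ref{single}). It is translation invariant and homogeneous of degree $-5n/4$. We can therefore regard it as a $[5/8,5/8]$-differential in each $z_j$. For any quad we put
$$F_n(\bD;\bz)=F_n\big(\varphi(\bD);\varphi(\bz)\big)\prod_j|\varphi'(z_j)|^{5/4},$$
where $\varphi:(D,x_4)\to(\H,\infty)$ is conformal.

\subsubsec{The four-leg operator} Let $e_1,\dots,e_4$ be the images of the corners under a conformal map $(D,z)\to(\D,0)$, and let $\crad(z)$ be the conformal radius. A direct substitution gives
\begin{equation}\label{eq: F1}
F_1(\bD;z)=3\cdot2^{-3/4}C_0\,\frac{m(z)}{\crad(z)^{5/4}},\qquad m(z)=\prod_{i<k\le 4}|e_i-e_k|^{1/3}.
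\end{equation}
In the notation of \cite{KM12}, $\kappa=6$ corresponds to $a=1/\sqrt3$ and $b=a/2$. Up to a constant, $F_1$ is the correlation function of the effective four-leg operator rooted at $z$. Each further point in \eqref{eq: F} is a vertex field with charges $\sigma=\sigma_*=-3a/2$, and neutrality is restored by one screening charge $3a$.

\subsection{Main results}

Fix lattice quads $\bD_0^\eta$ converging to the unit disc $\bD_0$ with equally spaced corners, and let
$$\varpi_\eta=\Phi_1(\bD_0^\eta;0)/F_1(\bD_0;0).$$
This is a constant multiple of the probability that the central hexagon is pivotal, so $\varpi_\eta\asymp\eta^{5/4}$. It is the only normalization we need.

\begin{thm}\label{main F}
If $\bD^\eta\to\bD$ and $z_1,\dots,z_n$ are distinct points of $D$, then
$$\lim_{\eta\to0}\ \varpi_\eta^{-n}\,\E\,[f\,\sigma(z_1)\cdots\sigma(z_n)]=F_n(\bD;\bz).$$
\end{thm}

We now leave the critical point. Let $D$ be a Jordan domain bounded by finitely many $C^1$ arcs, without cusps. Let $D^\eta$ be the largest connected union of hexagons in $D$, with corners closest to those of $\bD$. Given a bounded measurable function $\lambda:D\to\R$, let $\P_\lambda$ be the product measure under which a hexagon $H$ is black with probability
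$$\frac12+\frac1{2\varpi_\eta}\int_H\lambda(z)\,d^2z.$$
For constant $\lambda$ this is the usual near-critical window, $p-1/2\asymp\lambda\eta^{3/4}$.

\begin{thm}\label{main P}
With these definitions,
\begin{equation}\label{eq: main}
\lim_{\eta\to0}\P_\lambda[f=1]=F_0(\bD)+\sum_{n=1}^\infty\frac1{n!}\int_{D^n}F_n(\bD;\bz)\prod_{j=1}^n\lambda(z_j)\,d^2z_j.
\end{equation}
Moreover, $\int_{D^n}|F_n|\le C^n(n!)^{5/8}$ with $C=C(\bD)$, so the series converges absolutely for every $\lambda$. For constant $\lambda$, the limiting crossing probability is an entire function of $\lambda$ of order at most $8/3$.
\end{thm}

\begin{egs*}
(a) Turn the hexagons black one by one, at independent times uniform in $[0,1]$. For constant $\lambda$, the series \eqref{eq: main} is the limiting distribution function of the centered and rescaled time at which a crossing first appears.

(b) Two hexagons are \emph{in series} if, given the other colors, the crossing occurs exactly when both are black. They are \emph{in parallel} if it occurs exactly when at least one is black. Then $4\Phi_2=\P[\text{series}]-\P[\text{parallel}]$, and the rescaled limit of $\Phi_2$ is a complete elliptic integral,
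$$F_2(z_1,z_2)=\frac{F_1(z_1)F_1(z_2)}{3C_0}\,\big|(z_1-z_2)(z_1-\bar z_2)\big|^{3/2}\oint_{c_1}\frac{A(u)}{Y(u)^3}\,\frac{du}{2\pi i}.$$
\end{egs*}

\subsection{Earlier work and outline}

The case $n=0$ of Theorem~\ref{main F} is Smirnov's theorem \cite{Smirnov01}. The case $n=1$ follows by combining Zhan's two-curve Green's function \cite{Zhan20} with the coupling of Garban, Pete and Schramm \cite{GPS13}, and we use it as an input. For related computations with one interior point by conformal field theory, see \cite{CFN26}. The cases $n\ge2$ and Theorem~\ref{main P} appear to be new.

Screening is due to Dotsenko and Fateev \cite{DF84}, whose work also treats the thermal field of the Potts model as a field degenerate at level two. Formula \eqref{eq: main} is a convergent version of the corresponding conformal perturbation series. The same degenerate field occurs as a twist operator in \cite{GC06,SC09}. Screening integrals were used for SLE with boundary points by Dub\'edat \cite{Dubedat06}. Other exact percolation formulas have recently been obtained from explicit SLE martingales in \cite{MW26}. Our induction on the first point that the curve approaches follows the treatment of multi-point Green's functions in \cite{LW13}. The estimate in Section~\ref{sec: near} is in the spirit of the moment bounds of \cite{Nguyen88,Kiss14} and the annulus structures of \cite{GPS10}.

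In Section~\ref{sec: CFT} we show that $F_n$ is a martingale-observable for $\SLE_6$, and that it reduces to $\pa_{x_2}F_{n-1}$ when a point approaches the tip. In Section~\ref{sec: perc} we prove the same fusion rule for $\Phi_n$. Section~\ref{sec: proof} identifies the two by optional stopping, and Section~\ref{sec: near} sums the series.

\section{Screened vertex observables}\label{sec: CFT}

This section contains the four properties of $F_n$ that we need. Throughout it the quad is $(\H;x_1,x_2,x_3,\infty)$.

\subsection{Single-valuedness}

The integrand in \eqref{eq: J} is antisymmetric in the $u_k$ and regular on the diagonals. Hence the integral is an alternating multilinear function of the cycles. In each variable the integrand is $O(u^{-3})$ at infinity, so we may use the relation $c_1+\dots+c_n=0$. For every $j$ this gives
\begin{equation}\label{eq: omit}
J_n=(-1)^{n-j}\times\big(\text{the integral over }c_1,\dots,c_{j-1},c_{j+1},\dots,c_n\big).
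\end{equation}

By \emph{slanted cuts} we mean disjoint parallel segments from the points $z_j$ to $\R$, together with their mirror images.

\begin{lem}\label{single}
The function $J_n$ extends to a real-valued, symmetric, real-analytic function of distinct points of $\H$. Up to sign, it equals the integral \eqref{eq: J} taken around any $n-1$ members of a system of slanted cuts.
\end{lem}

\begin{proof}
Reflection in $\R$ shows that $J_n$ is real. Let two neighboring cuts exchange places. Use \eqref{eq: omit} to omit the longer one, and bend it so that it stays clear of the shorter one. This gives the analytic continuation. When we straighten the longer cut, $Y$ changes sign near the shorter cut and near no other remaining cut. At the same time the index of the omitted cut changes by one. The two signs cancel, so the continuation is again $J_n$.

A shear $x+iy\mapsto x+t|y|+iy$ deforms a system of slanted cuts into a system of vertical ones. The integral is analytic along this deformation, which proves the last statement.
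\end{proof}

\subsection{BPZ--Cardy equation}

\begin{prop}\label{BPZ}
Let $\zeta$ run over the $2n$ points $z_j,\bar z_j$. Then
\begin{equation}\label{eq: BPZ}
\Big[3\pa_{x_2}^2+\sum_{i=1,3}\frac{2\pa_{x_i}}{x_i-x_2}+\sum_\zeta\Big(\frac{2\pa_\zeta}{\zeta-x_2}-\frac{5/4}{(\zeta-x_2)^2}\Big)\Big]F_n=0.
\end{equation}
Thus $F_n$ is a martingale-observable for chordal $\SLE_6$ from $x_2$ to $x_4$.
\end{prop}

\begin{proof}
Give charges $q_p=1,-3/2,3$ to the points $p=x_i,\zeta,u_k$, respectively. Locally, $F_n$ is a constant multiple of the integral of $M=\prod(p-p')^{q_pq_{p'}/3}$, where the product is over pairs. With $h_p=q_p(q_p-1)/6$ we have
$$\Big[3\pa_{x_2}^2+\sum_{p\ne x_2}\Big(\frac{2\pa_p}{p-x_2}-\frac{2h_p}{(p-x_2)^2}\Big)\Big]M=0.$$
Indeed, after division by $M$, the terms in $(p-x_2)^{-1}(p'-x_2)^{-1}$ cancel, and the coefficient of $(p-x_2)^{-2}$ is $q_p^2/3-q_p+2q_p/3-2h_p=0$. The three values of $h_p$ are $0$, $5/8$ and $1$. The term with $p=u_k$ is therefore $\pa_{u_k}\big(2M/(u_k-x_2)\big)$, and it integrates to zero over a closed cycle. The last statement follows from It\^o's formula.
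\end{proof}

\subsection{Fusion with the tip}

We record that
\begin{equation}\label{eq: dF0}
\pa_{x_2}F_0=\frac{C_0(x_3-x_1)^{1/3}}{|\wh A(x_2)|^{2/3}},\qquad
F_1(z)=\frac{3y^{3/4}}{|z-x_2|}\,\Big|\frac{\wh A(x_2)}{\wh A(z)}\Big|\,\pa_{x_2}F_0,
\end{equation}
where $\wh A(u)=(u-x_1)(u-x_3)$ and $y=\Im z$.

\begin{prop}\label{fusion}
For $n\ge2$, locally uniformly in the other variables,
$$\lim_{z_n\to x_2}\frac{F_n(z_1,\dots,z_n)}{F_1(z_n)}=\frac{\pa_{x_2}F_{n-1}(z_1,\dots,z_{n-1})}{\pa_{x_2}F_0}.$$
\end{prop}

\begin{proof}
Write $v=x_2$. Choose slanted cuts such that the first $n-1$ avoid $v$, and integrate around these. The contours stay fixed as $z_n\to v$. So the limit exists locally uniformly and is real-analytic in the other variables. It is then enough to compute it when $\Re z_1<\dots<\Re z_{n-1}<v$.

Let $\wh Y$ be the function $Y$ for the first $n-1$ points, so that $\wh Y(v)=\prod_{j<n}|v-z_j|$. As $z_n\to v$,
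$$\frac{A(u)}{Y(u)^3}\to\frac{\wh A(u)}{(u-v)^2\,\wh Y(u)^3}.$$
Move the contour of $u_{n-1}$ to infinity. The other cuts contribute nothing by antisymmetry, and we are left with minus the residue at $v$. Since $\wh A(v)<0$, the factors containing $u_{n-1}$ yield $\pa_v(B^3)=3B^2\pa_vB$, where
$$B=|\wh A(v)|^{1/3}\,\wh Y(v)^{-1}\prod_{l\le n-2}(u_l-v).$$
The factor $B^2$ cancels the double poles in the remaining variables, and $\wh A(u_l)(u_l-v)=A(u_l)$. Hence
$$J_n\to3\,|\wh A(v)|^{2/3}\,\wh Y(v)^{-2}\,\pa_vG,\qquad G=|\wh A(v)|^{1/3}\,\wh Y(v)^{-1}J_{n-1}.$$
Let
$$Q=\prod_{j<n}\frac{y_j^{3/4}}{|\wh A(z_j)|}\prod_{j<k<n}|(z_j-z_k)(z_j-\bar z_k)|^{3/2},$$
which does not depend on $v$. In $F_n/F_1(z_n)$ the coefficient of $J_n$ tends to $Q\,\wh Y(v)^2$. So the limit is $3Q|\wh A(v)|^{2/3}\pa_vG$. Since $F_{n-1}=3C_0(x_3-x_1)^{1/3}QG$, the claim follows from \eqref{eq: dF0}.
\end{proof}

\subsection{A uniform estimate}

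We call points \emph{$\delta$-separated} if their mutual hyperbolic distances are at least $\delta$. Put
\begin{equation}\label{eq: R}
R_k=\min\Big(\min_{i\le3}|z_k-x_i|,\ \min_{l\ne k}|z_k-\bar z_l|\Big)\ \ge\ y_k.
\end{equation}

\begin{lem}\label{bound F}
For $\delta$-separated points and for every $j$,
$$|F_n(\bz)|\le C(n,\delta)\,F_1(z_j)\prod_{k\ne j}\crad(z_k)^{-5/4}\Big(\frac{y_k}{R_k}\Big)^2.$$
\end{lem}

\begin{proof}
Constants depend on $n$ and $\delta$. By separation, $d_{kl}:=|z_k-\bar z_l|\asymp|z_k-z_l|$. Consider segments from $z_k$ to $\R$ making an angle at most $\pi/4$ with the vertical. Those passing within $\epsilon y_k$ of $z_l$ have directions in a set of measure $O(\epsilon)$. For a small fixed $\epsilon$ we can therefore choose slanted cuts such that, for each $k$, the $k$-th cut stays at distance at least $\epsilon y_k$ from all other branch points.

Omit the $j$-th cut. If $R_k\le10y_k$, take for the $k$-th contour the boundary of the $\epsilon y_k/2$-neighborhood of the cut. Otherwise take the circle $|u-\Re z_k|=R_k/2$. These contours may cross each other and the other cuts. This does not matter, since each encloses only its own two branch points and so represents the required cycle on the Riemann surface of $Y$.

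The $k$-th contour has length $O(R_k)$. On it,
$$|u_k-z_k|\asymp|u_k-\bar z_k|\asymp R_k,\qquad |u_k-z_l|,\,|u_k-\bar z_l|\gtrsim d_{kl},\qquad|A(u_k)|\lesssim|A(z_k)|,$$
and $|u_k-u_l|\lesssim d_{kl}$. In $F_n/F_1(z_j)$, the factors that involve two indices $k,l\ne j$ contribute $O(d_{kl}^{\,3+3-3-3})=O(1)$. Those that involve $k$ and $j$ contribute $O(d_{kj}^{\,3-3})=O(1)$. Those that involve $k$ alone contribute $O(y_k^{3/4}R_k^{-2})$ after integration.
\end{proof}

\section{Fourier--Walsh coefficients}\label{sec: perc}

After listing the known facts that we use, we prove lattice counterparts of Lemma~\ref{bound F} and Proposition~\ref{fusion}.

\subsection{Known results}

The \emph{exploration} from $x_2$ repeatedly reveals a hexagon at the corner $x_2$ and attaches it to the boundary arc of its color. Until it reaches one of the \emph{far arcs} $(x_3x_4)$ and $(x_4x_1)$, the unexplored component adjacent to $x_4$ is a lattice quad $\bD^\eta_t$, and $f$ is the crossing indicator of this quad. Every explored hexagon is joined to the boundary by explored hexagons of its color. Unless it touches the boundary, it also has an explored neighbor of the other color. We write $\bD_t$ for the corresponding quad left by $\SLE_6$.

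\smallskip
(P1) If $\bD^\eta\to\bD$, then $\Phi_0\to F_0$. The exploration converges in law to $\SLE_6$, as a curve in the uniformizing disc and through its driving function \cite{Smirnov01,CN07,KS17}. We use a coupling in which the convergence is almost sure. Then $\bD^\eta_\tau\to\bD_\tau$ for the exit times $\tau$ of Section~\ref{sec: proof}, apart from countably many values of their parameters, which we exclude.

\smallskip
(P2) For $\eta\lesssim r\le R$, the probability that four alternating arms cross an annulus of radii $r,R$ is $\asymp(r/R)^{5/4}$ \cite{SW01,DGLZ24}. The probability of three, respectively six, disjoint arms, not all of one color, is $O((r/R)^{1/2})$, respectively $O((r/R)^2)$. (The true exponents are $2/3$ and $35/12$.) We also use arm separation and quasi-multiplicativity \cite{Nolin08}.

\smallskip
(P3) Consider a half-annulus of radii $r,R$ about a boundary point, in the uniformizing coordinate of a convergent sequence of lattice domains. For $j=1,2,3$, the upper limit of the probability that $j$ alternating arms cross it is $O((r/R)^{j(j+1)/6})$ \cite{SW01,Nolin08}. By submultiplicativity, three alternating arms cross a sector of opening $6\pi/5$ between radii $r\gtrsim\eta$ and $R$ with probability $O((r/R)^{3/2})$, uniformly in the mesh and the direction.

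\smallskip
Let $\nabla_zf$ be half the difference between the values of $f$ with the hexagon of $z$ colored black and white. Then
$$\Phi_n=\E\,[\nabla_{z_1}\cdots\nabla_{z_n}f].$$
If the integrand is non-zero, then each $z_k$ is pivotal for some coloring of the other $n-1$ hexagons. We then say that the points are \emph{jointly pivotal}. In that coloring, four alternating arms join $z_k$ to the four arcs.

\begin{lem}\label{bound Phi}
Let $\bD^\eta\to\bD$, where we allow corners to merge in the limit. For $\delta$-separated points and every $j$,
$$\limsup_{\eta\to0}\ \eta^{-5n/4}|\Phi_n|\le C(n,\delta)\,m(z_j)\prod_k\crad(z_k)^{-5/4}.$$
\end{lem}

\begin{proof}
For small $c=c(\delta)$ the discs $B(z_k,c\crad(z_k))$ are disjoint. If the points are jointly pivotal, each of these discs contains four arms from its center.

Map $(D,z_j)$ to $(\D,0)$. If a half-annulus separates a group of $l\ge2$ corners from $0$ and from the other corners, then $l-1$ alternating arms from $z_j$ must cross it. By (P3) the exponent of this event is $\frac13\binom l2$. There are at most three maximal half-annuli of this kind, and the product of the corresponding bounds is comparable to $\prod|e_i-e_k|^{1/3}=m(z_j)$. (If corners merge, one of the half-annuli can be taken arbitrarily long.) The discs about the $z_k$ have bounded hyperbolic diameter, so they meet only $O(n)$ dyadic scales of these half-annuli. Delete those scales. The remaining events depend on disjoint regions, and (P2), (P3) give the bound.
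\end{proof}

\subsection{The one-point function}

Call a disc \emph{pivotal} if $f$ changes when it is recolored from all white to all black. This means that both interfaces joining the corners reach it. We use two more results.

\smallskip
(P4) \cite[Section 3]{GPS13} There is $k>0$ with the following property. Take two lattice quads containing $B(z,R)$, and condition each on $B(z,r)$ being pivotal. The two configurations can be coupled so that, with probability $1-O((r/R)^k)$, the four interfaces from the corners, stopped at $B(z,r)$, leave the same quad around $z$.

\smallskip
(P5) \cite{Zhan20} Consider $2$-$\SLE_6$ in $\bD$ joining $x_1$ to $x_4$ and $x_2$ to $x_3$. As $r\to0$, the probability that both curves meet $B(z,r)$ is asymptotic to a universal constant times
$$\frac{r^{5/4}\,\crad(z)^{-5/4}\,m(z)}{\chi^{1/3}\,{}_2F_1(\frac13,\frac23;\frac43;\chi)}.$$

\begin{prop}\label{one point}
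Theorem~\ref{main F} holds for $n=1$.
\end{prop}

\begin{proof}
Given their pairing, the two interfaces converge to $2$-$\SLE_6$, by (P1) and the Markov property. The denominator in (P5) is a constant multiple of $F_0$, which is the probability of that pairing. The same holds for the other pairing. Therefore
$$\lim_{\eta\to0}\P[B(z,r)\text{ is pivotal}]=(c+o(1))\,r^{5/4}F_1(\bD;z),\qquad r\to0,$$
with a universal $c>0$.

Let $q(\bD^\eta)$ be the conditional probability that $z$ is pivotal, given that $B(z,r)$ is. Given the quad left around $z$, the probability that $z$ is pivotal depends only on that quad, and is $O((\eta/r)^{5/4})$. After a lattice translation, (P4) gives $|q(\bD^\eta)-q(\bD_0^\eta)|\lesssim r^k(\eta/r)^{5/4}$, while $q(\bD^\eta_0)\asymp(\eta/r)^{5/4}$. Since $2\Phi_1=\P[z\text{ is pivotal}]$, we conclude by letting $\eta\to0$ and then $r\to0$.
\end{proof}

\subsection{Fusion on the lattice}

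Let $\mathcal C$ be the space of configurations $(x_1,x_3,w_1,\dots,w_{n-1})$, where $x_1<0<x_3$ and the $w_k\in\H$ are distinct.

\begin{prop}\label{lattice fusion}
Let $n\ge2$, and suppose that Theorem~\ref{main F} holds for $n-1$. Given a compact set $K\subset\mathcal C$ and $\beta>0$, there is $\epsilon>0$ with the following property. Let $\bD^\eta\to\bD$. Suppose that $\varphi:(D,x_2,x_4)\to(\H,0,\infty)$ takes $(x_1,x_3,z_1,\dots,z_{n-1})$ into $K$, and that $|\varphi(z_n)|<\epsilon$. Then
$$\limsup_{\eta\to0}\big|\varpi_\eta^{-n}\Phi_n-F_n\big|\le\beta\,F_1(z_n)\,\Pi,\qquad\Pi=\prod_{k<n}\crad(z_k)^{-5/4}.$$
\end{prop}

\begin{proof}
We compare the effect of flipping $z_n$ with the effect of moving $x_2$. Constants depend only on $K$ and $n$. Put
$$w=\varphi(z_n),\qquad g=3\,|\varphi'(z_n)|^{5/4}\,(\Im w)^{3/4}/|w|.$$
By \eqref{eq: dF0}, $F_1(z_n)=g\,\pa_{x_2}F_0\,(1+O(\epsilon))\asymp g$, where derivatives in $x_2$ are taken in the coordinate $\varphi$. Let $\varphi^\eta\to\varphi$ uniformize $D^\eta$, and let $U_\rho=\{|\varphi^\eta|<\rho\}$. Fix $\rho_0$ so that $U_{2\rho_0}$ avoids $x_1$, $x_3$ and the discs $B(z_k,c\crad(z_k))$, $k<n$. Take $\epsilon,t\ll\rho\ll\rho_0$. A prime on a quad, or on its crossing indicator, means that $x_2$ has been moved to the point with coordinate $t$.

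\emph{Step 1: an inner quad.} Follow inwards every interface that starts on the crosscut $|\varphi^\eta|=\rho_0$, until it returns there or reaches $U_\rho$. The number $N$ of interfaces reaching $U_\rho$ is odd. If $N=1$, then $f=f'$, and $f$ does not depend on $\sigma(z_n)$. If $N=3$, the unexplored component at $x_2$ is a lattice quad $\Theta$, whose other corners are the three tips. Let $X$ be its crossing indicator. Then
$$f=f_0+ZX,\qquad f'=f_0+ZX',$$
where $f_0$ and $Z$ are determined by the colors outside $\Theta$. The quad $\Theta$ does not depend on $\sigma(z_1),\dots,\sigma(z_{n-1})$. With $\nabla=\nabla_{z_1}\cdots\nabla_{z_{n-1}}$, we get
\begin{align*}
\Phi_n(\bD^\eta)&=\E\big[\Phi_1(\Theta;z_n)\,\nabla Z;\,N=3\big]+\mathcal E_1,\\
\Phi_{n-1}(\bD'^{\,\eta})-\Phi_{n-1}(\bD^\eta)&=\E\big[(\Phi_0(\Theta')-\Phi_0(\Theta))\,\nabla Z;\,N=3\big]+\mathcal E_2,
\end{align*}
where $\mathcal E_1$ and $\mathcal E_2$ come from the event $N\ge5$.

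\emph{Step 2: arm estimates.} All these terms require four arms in the discs about $z_1,\dots,z_{n-1}$. Between radii $\rho$ and $\rho_0$ there are two alternating arms if $N=3$, and at least three if $N\ge5$. The term $\mathcal E_1$ also requires four arms about $z_n$, three arms between the scales $\Im w$ and $|w|$, and two arms between $|w|$ and $\rho$. The term $\mathcal E_2$ requires two arms between $t$ and $\rho$. By (P2) and (P3), in the upper limit as $\eta\to0$,
\begin{equation}\label{eq: errors}
\frac{\E[|\nabla Z|;N=3]}{\varpi_\eta^{n-1}}\lesssim\rho\,\Pi,\qquad
\frac{|\mathcal E_1|}{\varpi_\eta^{n}}\lesssim g\rho\,\Pi,\qquad
\frac{|\mathcal E_2|}{\varpi_\eta^{n-1}}\lesssim t\rho\,\Pi.
\end{equation}

\emph{Step 3: the main terms.} Uniformly over the possible $\Theta$, as $\eta\to0$,
$$\varpi_\eta^{-1}\Phi_1(\Theta;z_n)=F_1(\Theta;z_n)+o(1),\qquad \Phi_0(\Theta')-\Phi_0(\Theta)=F_0(\Theta')-F_0(\Theta)+o(1).$$
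To see this, pass to a subsequence along which $\Theta$ converges as seen from $z_n$. If the three tips stay distinct, use Proposition~\ref{one point} and (P1). Otherwise one of the far arcs of $\Theta$ shrinks to a point. Both lattice quantities require an arm to that arc, and both sides of each relation tend to $0$.

In the coordinate $\varphi^\eta$, the quad $\Theta$ contains the half-disc of radius $\rho/2$. Map it onto $\H$, fixing $0$ with derivative $1$ and sending its fourth corner to $\infty$. Let $k(\Theta)$ be the value of $\pa_{x_2}F_0$ for the image. Reflection, Koebe's theorems and \eqref{eq: dF0} give $k(\Theta)\lesssim1/\rho$ and
\begin{align*}
F_1(\Theta;z_n)&=g\,k(\Theta)\big(1+O(\epsilon/\rho)+o(1)\big),\\
F_0(\Theta')-F_0(\Theta)&=t\,k(\Theta)\big(1+O(t/\rho)+o(1)\big).
\end{align*}
Together with \eqref{eq: errors}, this shows that
$$\limsup_{\eta\to0}\Big|\frac{\Phi_n(\bD^\eta)}{g\,\varpi_\eta^n}-\frac{\Phi_{n-1}(\bD'^{\,\eta})-\Phi_{n-1}(\bD^\eta)}{t\,\varpi_\eta^{n-1}}\Big|\lesssim\Big(\rho+\frac{\epsilon+t}\rho\Big)\Pi.$$
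By assumption, the second fraction tends to $\pa_{x_2}F_{n-1}+O(t\,\Pi)$. By Proposition~\ref{fusion}, $F_n/g=\pa_{x_2}F_{n-1}+o(\Pi)$ as $\epsilon\to0$, uniformly on $K$. It remains to choose $\rho$ small, and then $t$ and $\epsilon$.
\end{proof}

\section{Connection between percolation and CFT}\label{sec: proof}

Both $\Phi_n$ and $F_n$ give martingales under the exploration. By Proposition~\ref{lattice fusion} they nearly agree once the curve is close to one of the points, provided that the rest of the configuration has not degenerated. In this section we control such degenerations and prove Theorem~\ref{main F}.

Fix $\bD^\eta\to\bD$ and $\bz$. Choose $d$ so that the discs $B(z_k,2d)$ are disjoint and contained in $D$. Constants may depend on these data. Hyperbolic distances increase as the domain shrinks, so the points stay $\delta$-separated for a fixed $\delta$.

For small $r,\theta>0$, let $\tau$ be the first time at which, for some $k$, either $\dist(z_k,\pa D_t)\le r$ or $m(z_k)\le\theta$ in $\bD_t$. We use the same definition on the lattice. For $\SLE_6$, $m(z_k)$ tends to $0$ as the curve swallows $z_k$ or hits a far arc, because corners then merge as seen from $z_k$. So $\tau$ is finite and precedes these events. Let $E_j$ be the event that $\dist(z_j,\pa D_\tau)\le r$ and that $D_\tau$ still contains all the points. Put $s_k=\min(d,\dist(z_k,\pa D_\tau))$.

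\subsection{The curve conditioned on a pivotal point}

Fix $j$, and let $T_r$ be the time at which $\SLE_6$ hits $\overline{B(z_j,r)}$. Let $M_t=F_1(\bD_t;z_j)$, continued by $0$ after the curve swallows $z_j$ or hits a far arc. This is a continuous martingale, bounded up to $T_r$. The densities $M_{T_r}/M_0$ are consistent as $r\to0$, and define a probability measure $\P^j$. It is the law of radial $\SLE(6;2,2,2)$ aimed at $z_j$. Let $\varphi_t:D_t\to\H$ be the chordal Loewner map, centered so that the tip goes to $0$.

\begin{lem}\label{tilt}
Almost surely under $\P^j$, the curve converges to $z_j$. On the event that it swallows none of the points, $\varphi_{T_r}(z_j)\to0$ as $r\to0$, and the images of $x_1$, $x_3$ and $(z_k)_{k\ne j}$ converge in $\mathcal C$.
\end{lem}

\begin{proof}
Let $r<\rho\ll\rho'<d$. Suppose that, on the lattice, $z_j$ is pivotal and the exploration goes from distance $\rho$ back to distance $\rho'$ before reaching $z_j$. Four interfaces join the corners to $z_j$, and one of them crosses the annulus between these radii three times. So there are six arms there. By (P2) the probability is $O(\eta^{5/4}(\rho/\rho')^{3/4})$. By Proposition~\ref{one point} and Fatou's lemma, the $\P^j$-probability of such a return before $T_r$ is $O((\rho/\rho')^{3/4})$, uniformly in $r$. This proves the first statement.

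Pass to the half-plane. We now have a continuous curve $\gamma[0,T]$ that first visits $z_j$ at the finite time $T$. By absolute continuity up to each $T_r$, it avoids the far arcs and the other points.

Suppose that $z_k$ lies in a bounded component of $\H\sm\gamma[0,T]$. Then a Jordan curve in $\gamma[0,T]\cup\R$ surrounds it. If this curve passes through $z_j$, replace a short arc around $z_j$ by a piece $\gamma[t_1,t_2]$, with $t_1,t_2<T$ close to $T$. The resulting loop still winds around $z_k$, and it lies in $\gamma[0,t]\cup\R$ for some $t<T$. So $z_k$ was swallowed before $T$.

On the event in the statement, all $z_k$, $k\ne j$, are therefore outside the hull at time $T$. Their images, and those of $x_1$ and $x_3$, converge to a point of $\mathcal C$. Finally, $\varphi_t(z_j)$ belongs to $\varphi_t(\gamma(t,T])$, and this set shrinks to $0$ by Beurling's estimate.
\end{proof}

\subsection{Close approaches to the other points}

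\begin{lem}\label{tails}
Let $r<\ve\ll d$, and let $B_j=E_j\cap\{\min_{k\ne j}s_k<\ve\}$. Write $B^\eta_j$ for the same event on the lattice. Uniformly in $r$ and $\theta$,
$$\limsup_{\eta\to0}\varpi_\eta^{-n}\,\E\big[|\Phi_n(\bD^\eta_\tau)|;B_j^\eta\big]\lesssim\ve^{3/4},\qquad\E\big[|F_n(\bD_\tau)|;B_j\big]\lesssim\ve^{1/4}.$$
\end{lem}

\begin{proof}
The first expectation is at most the probability that $B^\eta_j$ occurs and the points are jointly pivotal. Suppose $s_k<\ve$, and take a coloring of the other points for which $z_k$ is pivotal. The interface from $x_2$ comes within $2\ve$ of $z_k$, goes to $B(z_j,2r)$, and later returns to $z_k$. As above, this gives six arms about $z_k$ between radii $2\ve$ and $d$. There are also four arms about every point up to radius $d$. The first bound follows from (P2).

For the second bound we use the factors $(y_k/R_k)^2$ of Lemma~\ref{bound F}, computed in the half-plane coordinate of $\bD_\tau^\eta$. By that lemma, Proposition~\ref{one point} and Fatou's lemma, it is enough to prove
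\begin{equation}\label{eq: tail}
\E\Big[\prod_{k\ne j}s_k^{-5/4}\Big(\frac{y_k}{R_k}\Big)^2;\ B^\eta_j,\ z_j\text{ is pivotal}\Big]\lesssim\eta^{5/4}\ve^{1/4}.
\end{equation}
Fix $k\ne j$, and let $V$ be the component of $D^\eta_\tau\cap B(z_k,d)$ that contains $z_k$. Call the arcs of $\pa V$ inside the disc \emph{walls}. They are crosscuts of the disc, and the regions behind different walls are disjoint. The tip is near $z_j$, so each wall is lined by explored hexagons of one color. The nearest wall is at distance $s_k$ from $z_k$. Let $\rho_k$ be the distance to the second nearest wall, with $\rho_k=d$ if there is none.

\emph{Claim 1: $(y_k/R_k)^2\lesssim s_k/\rho_k$.} We may assume that $\omega=(s_k/\rho_k)^{1/2}$ is small. By Beurling's estimate, with probability $1-O(\omega)$ Brownian motion from $z_k$ leaves the domain before it leaves $B(z_k,\rho_k)$. It then exits through the nearest wall. Map $(D^\eta_\tau,z_k)$ to $(\D,0)$. The complement of that wall in the boundary becomes an arc of length $O(\omega)$, and it contains all four corners. Every other point $z_l$ is cut off from $z_k$ by an arc of $\pa V\cap\pa B(z_k,d)$. The image of this crosscut has diameter $O(\omega)$, and its endpoints lie on the same short arc. So all the other marked points are within $O(\omega)$ of the image of $x_4$. Sending that image to $\infty$, we get $R_k\gtrsim y_k/\omega$.

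\emph{Claim 2: behind a wall at distance $\rho$ there are three disjoint arms, not all of one color, between radii $2\rho$ and $d/2$.} Say the wall is black. Each hexagon lining it has an explored white neighbor, which is joined to $\pa D^\eta$ by a white path outside $D^\eta_\tau$. No hexagon can line the wall at two separate places. Indeed, together with $D^\eta_\tau$ it would enclose the lining hexagons in between, and their white neighbors. So the lining is a simple black path. Starting from its hexagon nearest to $z_k$, it gives two black arms, and the white path gives the third.

Hence there are three arms about $z_k$ between the scales $s_k$ and $\rho_k$, and six between $\rho_k$ and $d$. These arm events, for different $k$, and the four-arm event about $z_j$ depend on disjoint discs. Decompose the left side of \eqref{eq: tail} according to the dyadic sizes $s\le\rho$ of $s_k$ and $\rho_k$. By (P2), the point $z_j$ contributes $O(\eta^{5/4})$, and each other point contributes at most a constant times
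$$s^{-5/4}\cdot\frac s\rho\cdot\Big(\frac s\rho\Big)^{1/2}\rho^2=s^{1/4}\rho^{1/2}.$$
The sum of these terms is $O(1)$, and its part with $s\lesssim\ve$ is $O(\ve^{1/4})$.
\end{proof}

\subsection{Proof of Theorem~\ref{main F}}

We use induction on $n$. The cases $n=0,1$ are (P1) and Proposition~\ref{one point}, so let $n\ge2$.

On the lattice, $\Phi_n(\bD^\eta_t)$ is the conditional expectation of $f\sigma(z_1)\cdots\sigma(z_n)$. (We set it to $0$ if the last step cuts off a point or decides $f$.) By Proposition~\ref{BPZ} and Lemma~\ref{bound F}, $F_n(\bD_{t\wedge\tau})$ is a bounded martingale. Therefore
$$\varpi_\eta^{-n}\Phi_n(\bD^\eta)-F_n(\bD)=\E\,\Delta^\eta,\qquad\Delta^\eta=\varpi_\eta^{-n}\Phi_n(\bD^\eta_\tau)-F_n(\bD_\tau).$$
We have $|\Delta^\eta|\lesssim r^{-5n/4}$, so upper limits may be taken inside the expectation. There are three cases, according to the limiting curve.

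(i) If $m(z_k)=\theta$ at time $\tau$ for some $k$, then Lemmas~\ref{bound F} and~\ref{bound Phi} give $\limsup|\Delta^\eta|\lesssim\theta r^{-5n/4}$.

(ii) The events $B_j$ contribute $O(\ve^{1/4})$, by Lemma~\ref{tails} with $2\ve$ in place of $\ve$.

(iii) On $E_j\sm B_j$ we have $\tau=T_r$ and $\crad(z_k)\ge\ve$ for $k\ne j$. So Lemmas~\ref{bound F} and~\ref{bound Phi} give $\limsup|\Delta^\eta|\le C_\ve M_{T_r}$. Fix a compact set $K\subset\mathcal C$ and $\beta>0$. Let $G_r$ be the event that $\varphi_{T_r}$ satisfies the hypothesis of Proposition~\ref{lattice fusion}, with $z_j$ in the role of $z_n$. On $G_r$ the bound improves to $C_\ve\beta M_{T_r}$. By the definition of $\P^j$, this case contributes at most
$$C_\ve M_0\Big(\beta+\P^j\big[\text{no point is swallowed by time }T_r,\ G_r\text{ fails}\big]\Big).$$
By Lemma~\ref{tilt}, the upper limit of the last probability as $r\to0$ is at most the probability that no point is ever swallowed and the limiting configuration is not in the interior of $K$. This tends to $0$ as $K$ exhausts $\mathcal C$.

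Now let $\theta\to0$, then $r\to0$, then $\beta\to0$ and $K\uparrow\mathcal C$, and finally $\ve\to0$. We obtain $\E\,\Delta^\eta\to0$. \qed

\section{Near-critical crossing probabilities}\label{sec: near}

To sum the coefficients we need a bound that holds down to the lattice scale and up to the boundary, with controlled dependence on $n$. Let $\bD$ be as in Theorem~\ref{main P}. Let $\mathcal V$ be the finite set consisting of its corners and the non-smooth points of $\pa D$. Constants in this section depend only on $\bD$.

\subsection{Jointly pivotal points}

\begin{lem}\label{sum}
Let $z_1,\dots,z_n$ be centers of distinct hexagons of $D^\eta$, in any order, and put $d_j=\dist(z_j,\mathcal V\cup\{z_1,\dots,z_{j-1}\})$. Then
$$|\Phi_n(\bD^\eta;\bz)|\le C^n\prod_{j=1}^n(\eta/d_j)^{5/4}.$$
\end{lem}

\begin{proof}
\emph{One annulus.} Take an annulus of radii $r<R$ about $z_j$ that contains none of the points, with $4R\le\dist(z_j,\mathcal V)$. Let $y=\dist(z_j,\pa D)$. Decrease $R$ by a constant factor. Then $B(z_j,R)$ meets at most one of the four arcs. If it does meet one, we may also assume that $D\cap B(z_j,R)$ lies in a sector of opening $6\pi/5$, with vertex at the boundary point nearest to $z_j$. Joint pivotality forces four arms across the scales below $y$, and three arms in the sector across the scales above $y$. By (P2) and (P3) this event has probability at most $C(r/R)^{5/4}$, and it depends only on the annulus.

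\emph{The greedy order.} Suppose first that each $z_j$ maximizes $d_j$ among the points not yet listed. For $\rho>0$ let $\mathcal N_\rho=\mathcal V\cup\{z_j:d_j>\rho\}$. Every point is within distance $\rho$ of $\mathcal N_\rho$.

Consider the pairs $(z_j,\rho)$ with $\rho=2^k\eta<d_j$ and $k\ge k_0$, where $k_0$ is a large constant. There are $\sum_j\log_2(d_j/\eta)+O(n)$ of them. Call a pair \emph{isolated} if no other element of $\mathcal N_\rho$ is within $16\rho$ of $z_j$. If a pair is not isolated, choose such an element. The later of the two in our order, with $\mathcal V$ counted first, is a point $z_l$ with $\rho<d_l\le16\rho$. For each $l$ this allows at most four values of $\rho$ and, by packing, $O(1)$ points $z_j$. So all but $O(n)$ of the pairs are isolated.

To an isolated pair attach the annulus of radii $2\rho,4\rho$ about $z_j$. Every point is at distance at most $\rho$ or at least $15\rho$ from $z_j$, so the annulus contains none of them. These annuli are disjoint. Indeed, if $(z_l,\rho')$ is isolated, with $l\ne j$ and $\rho'\le\rho$, then $|z_l-z_j|>16\rho'$. Its annulus therefore lies either inside $B(z_j,2\rho)$ or outside $B(z_j,4\rho)$.

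Merge adjacent concentric annuli. This leaves $O(n)$ disjoint annuli. The estimate for one annulus and independence now prove the lemma for the greedy order.

\emph{Any order.} In an arbitrary order, the points with $d_j>2\rho$ are more than $2\rho$ away from each other and from $\mathcal V$. They are therefore within $\rho$ of distinct points of the greedy set $\mathcal N_\rho\sm\mathcal V$. So the $i$-th largest of the numbers $d_j$ is at most twice its greedy counterpart, and $\prod d_j$ is at most $2^n$ times its greedy value.
\end{proof}

\subsection{Proof of Theorem~\ref{main P}}

The density of $\P_\lambda$ with respect to the critical measure is $\prod_H\big(1+\sigma(H)\,\varpi_\eta^{-1}\int_H\lambda\big)$. Set $\Phi_n=0$ unless the points lie in distinct hexagons of $D^\eta$. Expanding the product gives the exact identity
\begin{equation}\label{eq: expansion}
\P_\lambda[f=1]=\sum_{n\ge0}\frac1{n!}\int_{D^n}\varpi_\eta^{-n}\,\Phi_n(\bD^\eta;\bz)\prod_{j=1}^n\lambda(z_j)\,d^2z_j.
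\end{equation}
Moving the points from the centers to arbitrary positions in their hexagons increases each $d_j$ by at most a constant factor. So Lemma~\ref{sum} gives
$$\varpi_\eta^{-n}|\Phi_n(\bD^\eta;\bz)|\le C^n\prod_jd_j^{-5/4}\qquad\text{on }D^n.$$
For a set $S$ of $k$ points, the region $\{\dist(z,S)\le t\}$ has area at most $\pi kt^2$. Splitting the integral at $t=k^{-1/2}$, we find
$$\int_D\dist(z,S)^{-5/4}\,d^2z\le Ck^{5/8}.$$
Integrating over $z_n,\dots,z_1$ in turn, we see that the majorant has integral at most $C^n(n!)^{5/8}$.

By Theorem~\ref{main F} and dominated convergence, each term of \eqref{eq: expansion} tends to the corresponding term of \eqref{eq: main}, and $\int_{D^n}|F_n|\le C^n(n!)^{5/8}$. The $n$-th term is at most $(C\|\lambda\|_\infty)^n(n!)^{-3/8}$, uniformly in $\eta$. So we may pass to the limit in the sum. The same bound shows that, for constant $\lambda$, the limit is an entire function of order at most $8/3$. \qed

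\begin{rmk*}
We have treated only crossing events with four corners. Proposition~\ref{BPZ} applies equally to integrands with more boundary charges, and we expect similar formulas for all connection probabilities of polygons. Lemma~\ref{bound F}, however, uses the fact that for four corners $F_1$ is a pure product, and it would need a replacement.
\end{rmk*}

\end{document}
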